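\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\TED}{\mathsf{TED}}
\newcommand{\BC}{\mathsf{BC}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathop{\mathbf{E}}}

\title{Data-Dependent LSH for the Tree Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give data structures with logarithmic approximation for nearest neighbor search under the tree edit distance ($\TED$). For $n$ ordered labeled trees with at most $s$ nodes each and any constant $\epsilon>0$, preprocessing takes time $n^{1+\epsilon}\poly(s)$ and a query takes time $n^{\epsilon}\poly(s)$. If the nearest tree is at distance $k$, the answer is at distance $O(k\log(k+1))$, so the approximation is always $O(\log s)$. With polynomial space, the query time drops to $\poly(s)\log n$. No embedding of $\TED$ into $\ell_1$ has distortion close to this.

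Our starting point is the dichotomy between dense and sparse regions that Jayaram, Waingarten and Zhang developed for the Earth Mover's Distance. We show that every distribution over trees has a dictionary of size $\poly(s)$ such that any tree is either close to the dictionary or carries many features that are rare under the distribution. An entropy-regularized linear program turns both cases into one hash function.

The construction also shows that $\sqrt{\TED}$ embeds into Hilbert space with quadratic average distortion $O(\log s)$, and it extends to arbitrary metric edit costs.
\end{abstract}

\tableofcontents

\section{Introduction}

A nearest neighbor data structure stores $n$ points of a metric space so that, given a query, it can find a stored point whose distance is within a factor $c$ of the smallest. One wants $c$ small, the space polynomial, and the query time far below $n$. This paper concerns the case where the points are trees.

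Consider rooted trees whose nodes have labels and whose children are ordered. An edit relabels a node, deletes a node (its children take its place), or inserts a node (the inverse of a deletion). The \emph{tree edit distance} $\TED(x,y)$ is the least number of edits that turn $x$ into $y$~\cite{Tai79,ZS89}. It is the standard way to compare RNA secondary structures, parse trees and XML documents. Similarity search under it has been studied in databases for over twenty years~\cite{GJKSY02,GK05,YKT05}.

The usual route to a provable guarantee is to embed the metric into $\ell_1$ and apply locality-sensitive hashing (LSH)~\cite{IM98}. For $\TED$ this route is costly already on strings, which are the trees of depth one. For strings of length $s$ it gives approximation $2^{O(\sqrt{\log s\log\log s})}$~\cite{OR07}, and a randomized embedding gives $O(r)$ at search radius $r$~\cite{CGK16}. A recent preprint shows that the first bound is the true $\ell_1$ distortion of edit distance, up to the constant in the exponent~\cite{OAI26}. The classical reductions from trees to strings lose a further factor, proportional to the height~\cite{Aku06} or, for bounded degree, to $s^{3/4}$~\cite{AFT10}. To our knowledge, it has been open whether $\TED$ admits polylogarithmic approximation with polynomial space and query time $n^{1-\Omega(1)}\poly(s)$. We show that it does.

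\begin{theorem}[Main result; see Theorem~\ref{thm:ann}]\label{thm:intro}
Fix a constant $\epsilon>0$. For $n$ trees with at most $s$ nodes over any alphabet, there are data structures with
\begin{itemize}
\item preprocessing time $n^{1+\epsilon}\poly(s)$ and query time $n^{\epsilon}\poly(s)$, or
\item preprocessing time $\poly(ns)$ and query time $\poly(s)\log n$,
\end{itemize}
and the following guarantee. If a query tree with at most $s$ nodes is at distance $k$ from the dataset, then with probability $9/10$ the answer is at distance $O(k\log(k+1))$. In particular, the approximation is $O(\log s)$.
\end{theorem}

The polynomial in $s$ has an absolute degree, which is large and which we have not optimized. We do not know whether the logarithmic factor is necessary.

\paragraph{Data-Dependent Hashing for $\TED$.} We avoid the embedding barrier by fitting the hash function to the dataset, as in~\cite{AINR14,AR15,ANNRW18}. Both the dataset and the query remain worst-case. The closest earlier work is that of Jayaram, Waingarten and Zhang~\cite{JWZ24}, who improved the approximation for the Earth Mover's Distance (EMD) on sets of size $s$ from $O(\log^2 s)$ to $\tilde O(\log s)$. We follow their plan, although each of its components has to be replaced.

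\paragraph{Average Distortion.} The hash family has a geometric consequence (Theorem~\ref{thm:avg}). For every distribution on trees with at most $s$ nodes, there is a map into Hilbert space whose squared distances never exceed $\TED$, and are on average at least an $\Omega(1/\log^2 s)$ fraction of it. This is an analogue for $\TED$ of Naor's average John theorem for normed spaces~\cite{Nao21}.

\subsection{Overview of Results and Techniques}

\paragraph{The Dichotomy of~\cite{JWZ24}.} Let $\mu$ be the uniform distribution on the dataset. A data-dependent hash function must keep every close pair together with good probability. However, it only has to separate a point from a far point \emph{drawn from $\mu$}. The construction of~\cite{JWZ24} summarizes $\mu$ by $\poly(s)$ sampled vectors, a number independent of $n$. A point close to the summary is \emph{locally dense}. It is hashed with the help of the summary, at a loss that is only logarithmic in its distance to the summary. Any other point rarely collides with a draw from $\mu$, even under a weak data-independent hash function. The two hash functions are then glued together.

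Two obstacles arise for trees.
\begin{itemize}
\item \textbf{Challenge 1.} A set of vectors has canonical parts that can be compared with a summary one at a time. A tree does not. All its small fragments may be common while their arrangement is rare, and the rarity may appear at any scale.
\item \textbf{Challenge 2.} One insertion can group any number of siblings under a new node. Balanced decompositions of two close trees may therefore be very different, and a hash function cannot rely on them.
\end{itemize}

\paragraph{Step 1: A Saturated Dictionary.} Our summary is a \emph{dictionary} $D$ of tree fragments. A \emph{candidate} is, roughly, a composition of two members of $D$. The \emph{advantage} of a candidate $u$ on a piece $w$ of a tree is the amount by which $u$ approximates $w$ better than all of $D$ does. While some candidate has positive advantage somewhere in more than an $\alpha$ fraction of the data, we add it to $D$. This stops after $\poly(s/\alpha)$ steps. From then on, a positive advantage is a rare feature.

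\paragraph{Step 2: Trees Far from the Dictionary.} Suppose that a piece $w$ is composed of $w_1$ and $w_2$. Composing their nearest members of $D$ gives a candidate with advantage at least
\[ \TED(w,D)-\TED(w_1,D)-\TED(w_2,D). \]
\begin{quote}
\textbf{Key Idea 1:} These quantities telescope over a recursive decomposition of a tree $x$. If $x$ is at distance $\Delta$ from $D$, a decomposition of depth $O(\log\Delta)$ suffices. Hence $x$ has disjoint pieces with total advantage $\Omega(\Delta/\log\Delta)$.
\end{quote}
The losses of the levels add here, whereas they multiply in the recursion of~\cite{OR07}. Moreover, $r$ edits destroy at most $2r$ of the total advantage of disjoint pieces. So when $\Delta/\log\Delta\gg r$, every tree within distance $r$ of $x$ shares most of these rare features.

\paragraph{Step 3: Gluing.} Each tree can now name either a nearby member of $D$ or a rare feature. Close trees must give the same name without knowing each other.
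\begin{quote}
\textbf{Key Idea 2:} The decomposition is used only in the analysis. The hash function uses the polytope of \emph{all} fractional packings of pieces, which moves little under an edit. It takes the point of this polytope that maximizes mass plus entropy, and samples a coordinate from that point.
\end{quote}
The nearby members of $D$ are additional coordinates of the polytope, so the hash function never has to decide whether a tree is locally dense. Besides Theorem~\ref{thm:intro}, this gives hashing with constant collision probabilities.

\begin{theorem}[Data-dependent LSH for $\TED$]\label{thm:lsh-intro}
Let $r\ge1$ and $0<p_2<p_1<1$, and put $K=\log(2s/p_2)/(1-p_1)^2$. Every finitely supported distribution on trees with at most $s$ nodes has an $(r,cr,p_1,p_2)$-sensitive hash family (Definition~\ref{def:lsh}) with $c=O(K\log(2Kr))$. For constant $p_1,p_2$ and $r\le 2s$, this is $O(\log^2 s)$.
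\end{theorem}

\subsection{Other Related Work}

\paragraph{Searching Strings and Trees.} For strings, Indyk~\cite{Ind04} obtains constant approximation with space $n^{s^{\delta}}$ for any constant $\delta>0$. McCauley~\cite{McC21} obtains approximation $c$ with query time $\tilde O(s3^rn^{1/c})$. For trees, Garofalakis and Kumar~\cite{GK05} give a polylogarithmic embedding into $\ell_1$ when moving a subtree counts as one edit, which is a different metric. The filters of~\cite{GJKSY02,YKT05} bound $\TED$ from below and have no sublinear worst-case query time. For recent approximation algorithms for a single pair of trees, see~\cite{HKNS26}.

\paragraph{Sources of the Tools.} A choice between a dense ball and a sparse cut already drives Indyk's data structure for $\ell_\infty$~\cite{Ind01}. Growing a dictionary by merging frequent pairs is familiar from grammar compression~\cite{LM00}. Our decomposition is a weighted form of Brent's balancing argument~\cite{Bre74}, and decompositions into forests and contexts are standard for $\TED$ (e.g.,~\cite{DGHKS23}). Entropy is a common way to stabilize an optimizer, as in the exponential mechanism~\cite{MT07}. The last step of the hash function is correlated sampling~\cite{KT02,Cha02}. Average distortion was introduced by Rabinovich~\cite{Rab08}; its connection to nearest neighbor search is developed in~\cite{ANNRW18,KNT21}.

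\section{Preliminaries}

\paragraph{Notation.} We write $\log$ for $\log_2$ and $a_+$ for $\max(a,0)$. Inequalities between vectors are coordinatewise. A label fits in a machine word, and arithmetic on reals takes unit time. For probability vectors $\pi,\pi'$, let $\BC(\pi,\pi')=\sum_i\sqrt{\pi(i)\pi'(i)}$. For nonnegative vectors $q,p$, let $\KL(q\|p)=\sum_i(q_i\ln(q_i/p_i)-q_i+p_i)$.

\paragraph{Forests and Contexts.} We write an ordered forest as a balanced string of parentheses, in which a node with label $\sigma$ is a matched pair $(_\sigma\ )_\sigma$. Deleting a node erases its two parentheses. The number of nodes of $x$ is $|x|$. The set of forests with at most $s$ nodes is $\F_s$; it has diameter at most $2s$. We prove all results for forests.

A \emph{context} is a forest with one extra symbol $\star$, the \emph{hole}, placed anywhere in the string. The hole is not a node and is never edited. A \emph{letter} is a context of the form $(_\sigma\star)_\sigma$. A \emph{term} is a forest or a context. The distance $\TED$ is a metric on each kind of term, and we set it to $\infty$ between terms of different kinds.

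\begin{fact}[\cite{Tai79,ZS89}]\label{fact:script}
Between two terms of the same kind, some optimal edit script first deletes nodes, then relabels some of the remaining nodes, and then inserts nodes. The distance can be computed in polynomial time. Both statements also hold when the edit costs form a metric.
\end{fact}

For contexts, apply the cited results with the hole as a leaf that is prohibitively expensive to edit. The nodes that are neither deleted nor inserted are \emph{kept}. Their parentheses occur in the same order in both terms.

A \emph{composition} $w_1\circ w_2$ is either the concatenation $w_1w_2$ of two terms with at most one hole in total, or the substitution $w_1[w_2]$ of a term $w_2$ for the hole of a context $w_1$. An edit of either part is an edit of the whole. So, for the same operation on both sides,
\begin{equation}\label{eq:subadd}
\TED(w_1\circ w_2,\ u_1\circ u_2)\le\TED(w_1,u_1)+\TED(w_2,u_2).
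\end{equation}

\begin{definition}[Pieces]
Number the positions of a forest $x$ by $1,\dots,2|x|$. A \emph{piece} of $x$ is given by two or four cut points in $\{0,\dots,2|x|\}$.
\begin{itemize}
\item Cut points $i_1\le i_2$ \emph{cover} the positions in $(i_1,i_2]$. They define the forest of nodes whose two parentheses are both covered.
\item Cut points $i_1\le i_2\le i_3\le i_4$ cover $(i_1,i_2]\cup(i_3,i_4]$. They define the context of nodes whose two parentheses are both covered, with the hole between the two intervals.
\end{itemize}
A piece is \emph{closed} if the partner of each covered parenthesis is covered.
\end{definition}

We use the same symbol for a piece and its term. A forest in $\F_s$ has at most $(2s+1)^4$ pieces.

\section{Nearest Neighbors and Data-Dependent Hashing}

\begin{definition}[Near neighbor problem]
In the $(c,r)$-near neighbor problem, we preprocess a set $P\subset\F_s$ of $n\geq 2$ forests. For each fixed $q\in\F_s$ with $\TED(q,P)\le r$, the data structure must return a member of $P$ within distance $cr$ of $q$ with probability at least $9/10$.
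\end{definition}

\begin{definition}[Data-dependent hashing]\label{def:lsh}
Let $\mu$ be a distribution on $\F_s$. A random function $h$ on $\F_s$ is \emph{$(r,cr,p_1,p_2)$-sensitive for $\mu$} if the following hold.
\begin{itemize}
\item \textbf{Close pairs.} If $\TED(x,y)\le r$, then $\Pr[h(x)=h(y)]\ge p_1$.
\item \textbf{Buckets.} Each hash value $i$ is designated \emph{dense} or \emph{sparse}. If $i$ is dense, then $h^{-1}(i)$ has diameter at most $cr$. If $i$ is sparse, then $\mu(h^{-1}(i))\le p_2$.
\end{itemize}
\end{definition}

The second condition implies the one in~\cite{JWZ24}: for each $x$, a draw from $\mu$ is both farther than $cr$ from $x$ and in the bucket of $x$ with probability at most $p_2$. The next lemma is the reduction of~\cite{IM98,JWZ24}. We include its short proof in Section~\ref{sec:ann}.

\begin{lemma}\label{lem:reduction}
Let $p_2\le1/2$. Suppose that, for the uniform distribution on any $m$ forests, an $(r,cr,p_2^{\epsilon},p_2)$-sensitive function can be drawn in time $m\tau$ and evaluated in time $\tau$. Then the $(c,r)$-near neighbor problem can be solved with query time $O((n/p_2)^{\epsilon}\tau\log n)$, and with preprocessing time $n$ times larger.
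\end{lemma}

\section{A Hash Family for $\TED$}

This section states three lemmas and builds the hash family from them. The lemmas are proved in Sections~\ref{sec:dict}--\ref{sec:transfer}.

\subsection{Three Ingredients}

\begin{definition}[Dictionaries and candidates]
A \emph{dictionary} is a finite set $D$ of terms that contains the empty forest and the bare hole $\star$. Its \emph{candidates} are the compositions of two members of $D$, the pieces of the forests in $D$, and all letters. The \emph{advantage} of a candidate $u$ on a term $w$ is
\[ \adv(w,u)=\big(\TED(w,D)-\TED(w,u)\big)_+ . \]
A candidate $u$ is \emph{active} for a forest $x$ if $\adv(w,u)>0$ for some piece $w$ of $x$.
\end{definition}

Note that $\TED(w,D)\le|w|$, and that $\adv(\cdot,u)$ is $2$-Lipschitz.

\begin{definition}[Witness polytope]
A \emph{packing} of $x$ assigns a weight $\lambda_{w,u}\ge0$ to each piece $w$ of $x$ and each candidate $u$, so that the pairs covering any one position have total weight at most $1$. The \emph{witness polytope} $\W(x)$ consists of the vectors $v$, indexed by candidates, for which some packing satisfies
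\[ 0\le v_u\le\sum_w\lambda_{w,u}\,\adv(w,u)\qquad\text{for all }u. \]
\end{definition}

Every vector in $\W(x)$ is supported on candidates active for $x$. The first ingredient makes these candidates rare. The second shows that a forest far from $D$ has a heavy witness. The third shows that witnesses survive edits.

\begin{lemma}[Saturated dictionary]\label{lem:dict}
Let $\mu$ be supported on $n$ forests in $\F_s$, and let $\alpha\in(0,1)$. In time $n\cdot\poly(s/\alpha)$ one can compute a dictionary $D$, whose members have at most $2s$ nodes, such that:
\begin{enumerate}
\item Every candidate is active for $y\sim\mu$ with probability at most $\alpha$.
\item At most $s$ letters are active for any $x\in\F_s$.
\item The members of $D$ and the candidates other than letters number at most $N-s$ in total, where $8\le N\le(2s/\alpha)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Heavy witnesses]\label{lem:heavy}
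For any dictionary $D$ and any $x\in\F_s$ with $\Delta=\TED(x,D)\ge1$, some $v\in\W(x)$ has
\[ \|v\|_1\ge\frac{\Delta}{5\log\Delta+11}. \]
\end{lemma}

\begin{lemma}[Stable witnesses]\label{lem:transfer}
For any dictionary, any $x,y\in\F_s$ and any $v\in\W(x)$, there is $v'\in\W(y)$ with $v'\le v$ and $\|v-v'\|_1\le2\,\TED(x,y)$.
\end{lemma}

\subsection{Main Theorems}

Fix $\mu$ and $\alpha$, and take $D$ and $N$ from Lemma~\ref{lem:dict}. Let $T\ge1$ be a power of two, and put
\[ R=100\,T\log(2T). \]
We use one \emph{sparse coordinate} for each candidate and, separately, one \emph{dense coordinate} for each forest $z\in D$. A sparse coordinate is \emph{available} to $x$ if its candidate is active for $x$. A dense coordinate $z$ is available to $x$ if $\TED(x,z)<R$. At most $N$ coordinates are available to any $x\in\F_s$.

\begin{theorem}[Stable distributions]\label{thm:dist}
Suppose that $T\le N$. There are probability vectors $\pi_x$ for $x\in\F_s$, each supported on the coordinates available to $x$, such that
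\[ \BC(\pi_x,\pi_y)\ge N^{-60\,\TED(x,y)/T}\qquad\text{whenever }\TED(x,y)\le T/18. \]
\end{theorem}

\begin{theorem}[Hashing]\label{thm:hash}
Let $1\le r\le T/18$ and $b=120\,(r/T)\ln N$. For any $\zeta\in(0,1)$, there is an $(r,2R,p_1,\alpha)$-sensitive function for $\mu$ with
\[ p_1=e^{-b-2\sqrt b}-\zeta. \]
It can be evaluated in time $\poly(s/\alpha,\log(1/\zeta))$, and drawn in $n$ times that time.
\end{theorem}

Theorem~\ref{thm:lsh-intro} follows by taking $\alpha=p_2$, $\zeta=(1-p_1)/4$, and the least $T$ for which $b\le(1-p_1)^2/16$. In Section~\ref{sec:ann} we prove the formal version of the main result.

\begin{theorem}[Near neighbor search for $\TED$]\label{thm:ann}
For $r\ge1$ and $\epsilon\in(0,1)$, the $(c,r)$-near neighbor problem in $\F_s$ can be solved with either of the following guarantees.
\begin{enumerate}
\item[(a)] Approximation $c=O(\epsilon^{-2}\log(2r/\epsilon))$, preprocessing time $n^{1+\epsilon}\poly(s/\epsilon)$, and query time $n^{\epsilon}\poly(s/\epsilon)$.
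\item[(b)] Approximation $c=O(\log(2r))$, preprocessing time $\poly(ns)$, and query time $\poly(s)\log n$.
\end{enumerate}
\end{theorem}

To obtain Theorem~\ref{thm:intro}, build one structure for each power of two $r\le4s$, together with a search tree for exact matches. Query all of them and return the closest answer.

\subsection{Gluing: Proofs of Theorems~\ref{thm:dist} and~\ref{thm:hash}}

Let $\Q(x)$ be the set of vectors $p=(v,a)/T$, with $v$ on the sparse coordinates and $a$ on the dense ones, such that $\|p\|_1\le1$, $v\in\W(x)$, and
\[ 0\le a_z\le\theta_z\,(R-\TED(x,z))_+\qquad\text{for some probability vector $\theta$ on the forests of $D$.} \]
This is a polytope supported on the coordinates available to $x$. It is closed under decreasing coordinates towards zero.

\begin{claim}\label{cl:glue}
Each $\Q(x)$ contains a probability vector. For each $p\in\Q(x)$ and $y\in\F_s$, there is $p'\in\Q(y)$ with $p'\le p$ and $\|p-p'\|_1\le3\,\TED(x,y)/T$.
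\end{claim}

\begin{proof}
For the first part, it suffices to find $(v,a)$ of mass at least $T$ and scale it down. Call $x$ \emph{locally dense} if $\TED(x,D)\le R/2$. In that case, put all of $\theta$ on the nearest $z\in D$, which allows $a_z=R/2\ge T$.

Otherwise, write $\ell=\log(2T)\ge1$, so that $\TED(x,D)>50T\ell$. The bound in Lemma~\ref{lem:heavy} increases with $\Delta$, and
\[ 5\log(50T\ell)+11=5\log25+5\ell+5\log\ell+11\le35+10\ell\le50\ell. \]
So $\W(x)$ contains a vector of mass at least $T$.

For the second part, apply Lemma~\ref{lem:transfer} to $v$. Keep $\theta$, and replace $a_z$ by the smaller of $a_z$ and $\theta_z(R-\TED(y,z))_+$. The two changes lose mass at most $2\,\TED(x,y)$ and $\TED(x,y)$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Let $\Lambda=\ln N\ge2$, and define
\[ H(p)=\sum_ip_i\ln(1/p_i),\qquad U(p)=\Lambda\|p\|_1+H(p). \]
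Let $p_x$ be the unique maximizer of $U$ on $\Q(x)$, and let $\pi_x=p_x/\|p_x\|_1$. We will use twice that a vector of mass $m$ with at most $N$ nonzero coordinates has $H\le m\ln(N/m)$.

\emph{The maximizer is heavy.} Since $\Q(x)$ contains a probability vector, $U(p_x)\ge\Lambda$. With $m=\|p_x\|_1$, we also have $U(p_x)\le2\Lambda m+m\ln(1/m)\le2\Lambda m+1/e$. Hence $m\ge1/3$.

\emph{The maximum is stable.} Assume $x\ne y$, and put $\eta=3\,\TED(x,y)/T$. Then $1/N\le\eta\le1/6$. Let $p'\in\Q(y)$ be obtained from $p_x$ by Claim~\ref{cl:glue}. The function $t\ln(1/t)$ is subadditive, so
\[ H(p_x)-H(p')\le H(p_x-p')\le\eta\ln(N/\eta)\le2\Lambda\eta. \]
Thus $U(p')\ge U(p_x)-3\Lambda\eta$. Exchanging $x$ and $y$ gives $U(p_x)\ge U(p_y)-3\Lambda\eta$. Together,
\begin{equation}\label{eq:nearopt}
U(p_y)-U(p')\le6\Lambda\eta.
\end{equation}

\emph{The maximizer is stable.} The function $t\ln(1/t)$ has infinite slope at $0$. So $p_y$ is positive on every coordinate on which some vector of $\Q(y)$ is positive, and we differentiate in those coordinates. By direct calculation and the optimality of $p_y$,
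\begin{equation}\label{eq:bregman}
U(p_y)-U(p')=\KL(p'\|p_y)-\langle\nabla U(p_y),p'-p_y\rangle\ge\KL(p'\|p_y).
\end{equation}
Let $m'=\|p'\|_1\ge m-\eta\ge1/6$, and let $\pi'=p'/m'$. Then
\[ \KL(p'\|p_y)=m'\,\KL(\pi'\|\pi_y)+\KL\big(m'\,\big\|\,\|p_y\|_1\big)\ge m'\,\KL(\pi'\|\pi_y). \]
With \eqref{eq:nearopt} and \eqref{eq:bregman}, this gives $\KL(\pi'\|\pi_y)\le36\Lambda\eta$. By Jensen's inequality,
\[ \BC(\pi',\pi_y)=\E_{i\sim\pi'}\sqrt{\pi_y(i)/\pi'(i)}\ge e^{-\KL(\pi'\|\pi_y)/2}\ge e^{-18\Lambda\eta}. \]
Finally, $\pi_x\ge(m'/m)\pi'\ge(1-3\eta)\pi'$, and $\sqrt{1-3\eta}\ge e^{-3\eta}\ge e^{-2\Lambda\eta}$. Therefore $\BC(\pi_x,\pi_y)\ge e^{-20\Lambda\eta}$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hash}]
If $T>N$, then $2R$ exceeds the diameter of $\F_s$, and a constant function works. Otherwise, draw an independent standard exponential variable $\xi_i$ for each coordinate, and let
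\[ h(x)=\operatorname*{argmin}_{i:\ \pi_x(i)>0}\ \xi_i/\pi_x(i). \]

\emph{Buckets.} The value $h(x)$ is available to $x$. So the bucket of a dense coordinate $z$ lies within distance $R$ of $z$. The bucket of a sparse coordinate has measure at most $\alpha$ by Lemma~\ref{lem:dict}.

\emph{Close pairs.} Let $\TED(x,y)\le r$, and let $i$ lie in both supports. Integrating over $\xi_i$ gives
\[ \Pr[h(x)=h(y)=i]=\Big(\sum_j\max\Big\{\frac{\pi_x(j)}{\pi_x(i)},\frac{\pi_y(j)}{\pi_y(i)}\Big\}\Big)^{-1}\ge\frac{\min\{\pi_x(i),\pi_y(i)\}}{\sum_j\max\{\pi_x(j),\pi_y(j)\}}. \]
Let $t=\frac12\|\pi_x-\pi_y\|_1$. The coordinatewise minima sum to $1-t$ and the maxima sum to $1+t$. By Cauchy--Schwarz and Theorem~\ref{thm:dist}, we have $1-t^2\ge\BC(\pi_x,\pi_y)^2\ge e^{-b}$, and so $t\le\sqrt b$. Hence
\begin{equation}\label{eq:collide}
\Pr[h(x)=h(y)]\ge\frac{1-t}{1+t}=\frac{1-t^2}{(1+t)^2}\ge e^{-b-2\sqrt b}.
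\end{equation}

\emph{Running time.} We compute $D$ once, and draw and store each $\xi_i$ when it is first needed. Given $x$, Fact~\ref{fact:script} yields all positive advantages. These describe $\Q(x)$ by a rational linear program of size $\poly(s/\alpha)$. The function $U$ is strongly concave on $\Q(x)$. So the ellipsoid method~\cite{GLS88} finds, deterministically and within the stated time, a probability vector on the available coordinates within $\ell_1$ distance $\zeta/2$ of $\pi_x$. Using this vector preserves the bucket condition. It changes $t$ by at most $\zeta/2$, and so changes $(1-t)/(1+t)$ in \eqref{eq:collide} by at most $\zeta$.
\end{proof}

\section{Ingredient 1: The Dictionary and Proof of Lemma~\ref{lem:dict}}\label{sec:dict}

Start with the dictionary that contains only the empty forest and $\star$. While some candidate of the current dictionary is active for $y\sim\mu$ with probability greater than $\alpha$, add it to the dictionary. The first item of the lemma holds when this process stops.

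To bound the number of rounds, consider
\[ \Psi(D)=\E_{y\sim\mu}\Big[\sum_{w\text{ a piece of }y}\TED(w,D)\Big]. \]
Initially $\Psi\le s(2s+1)^4$, and no summand ever increases. If the added candidate is active for $y$, then some summand of $y$ decreases by at least $1$, because distances are integers. Each round therefore decreases $\Psi$ by more than $\alpha$, and
\[ |D|\le2+s(2s+1)^4/\alpha. \]
An added candidate $u$ satisfies $\TED(w,u)<\TED(w,D)\le s$ for some $w$ with $|w|\le s$. Hence $|u|\le2s$. There are at most $2|D|^2$ compositions of members, and at most $(4s+1)^4|D|$ pieces of members. This proves the third item.

Suppose that the label $\sigma$ does not occur in a context $w$. To turn $w$ into $(_\sigma\star)_\sigma$, every node of $w$ must be deleted or relabeled. This costs at least $|w|\ge\TED(w,D)$, so the advantage is zero. Thus a letter can be active for $x$ only if its label occurs in $x$, which proves the second item.

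In each round we list the active candidates of each of the $n$ forests in time $\poly(s/\alpha)$, and add up their probabilities. This gives the running time. \qed

\section{Ingredient 2: Heavy Witnesses and Proof of Lemma~\ref{lem:heavy}}\label{sec:heavy}

A \emph{decomposition} of a forest $x$ is a rooted binary tree of closed pieces of $x$, with $x$ at the root. Each internal piece must be a composition of its two children, and the children must partition the positions that it covers.

\begin{lemma}[Balanced decomposition]\label{lem:decomp}
Let $m\ge1$, and suppose that at most $m$ nodes of $x$ are marked. Then $x$ has a decomposition with at most $5\log m+6$ levels, in which each leaf is a letter or has no marked node.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:heavy} assuming Lemma~\ref{lem:decomp}}

Let $z\in D$ be at distance $\Delta$ from $x$, and fix an optimal script from $z$ to $x$ as in Fact~\ref{fact:script}. Mark the nodes of $x$ that were inserted or relabeled. Also mark a kept node if, in $z$, one of its parentheses comes immediately after a parenthesis of a deleted node. Each edit causes at most two marks. So Lemma~\ref{lem:decomp} with $m=2\Delta$ gives a decomposition with at most $L=5\log\Delta+11$ levels.

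\begin{claim}\label{cl:leaf}
Every leaf of this decomposition is a candidate.
\end{claim}

\begin{proof}
Letters are candidates, so let $w$ be a leaf with no marked node. Since $w$ is closed, all the parentheses it covers belong to unmarked nodes. These nodes are kept and have the same labels in $z$.

Take two such parentheses that are adjacent in $x$. In $z$, only parentheses of deleted nodes can lie between them. There are none, because otherwise the node of the second parenthesis would be marked. So each interval of $w$ corresponds to an interval of $z$, in the same order and with the same matching of parentheses. An empty first or second interval can be placed at the start or end of $z$, respectively. Hence $w$ equals a piece of $z$.
\end{proof}

We now assign a candidate $u_w$ to each piece $w$ of the decomposition. For a leaf, let $u_w=w$. This is a candidate by Claim~\ref{cl:leaf}, and $\adv(w,u_w)=\TED(w,D)$. For an internal piece $w=w_1\circ w_2$, let $u_1,u_2\in D$ be nearest to $w_1,w_2$. They are of the same kinds as $w_1,w_2$, so $u_w=u_1\circ u_2$ is defined. By \eqref{eq:subadd},
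\[ \adv(w,u_w)\ge\TED(w,D)-\TED(w_1,D)-\TED(w_2,D). \]
When we sum over the decomposition, all terms cancel except that of the root:
\[ \sum_w\adv(w,u_w)\ge\TED(x,D)=\Delta. \]
A position is covered at most once on each level. So giving weight $1/L$ to each pair $(w,u_w)$ defines a packing, and it yields a vector in $\W(x)$ of mass at least $\Delta/L$. \qed

\subsection{Proof of Lemma~\ref{lem:decomp}}

Define the \emph{blocks} of $x$ recursively, starting with $x$ itself. A block with at least two trees has two child blocks: its first tree and the rest. A block that is a single tree has one child block: the possibly empty forest below its root.

If the block $B'$ is $B$ or a descendant of $B$, let $B/B'$ be the context obtained from $B$ by replacing $B'$ with the hole. Blocks and these \emph{quotients} are closed pieces, and we use no others. The \emph{weight} of a piece is its number of marked nodes. We show how to split a piece of weight $t\ge1$, within five levels, into letters and pieces of weight at most $t/2$.

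\textbf{Case 1: a block $B$.} Let $B'$ be a lowest block of weight greater than $t/2$ among $B$ and its descendants. Split $B=(B/B')[B']$, where $B/B'$ has weight less than $t/2$. The block $B'$ is not empty. It is either the concatenation of its two children, or a letter with its only child substituted for the hole. Split it accordingly. Its children have weight at most $t/2$ by the choice of $B'$. This takes two levels.

\textbf{Case 2: a quotient $B/B'$.} Let $B=B_0,B_1,\dots,B_j=B'$ be the chain of blocks from $B$ to $B'$. Let $i$ be least such that $B/B_{i+1}$ has weight greater than $t/2$. In two levels, split
\[ B/B'=(B/B_i)\big[(B_i/B_{i+1})[B_{i+1}/B']\big]. \]
The first and last pieces have weight at most $t/2$. If the middle piece is not a letter, it is a concatenation of the bare hole and the other child $A$ of $B_i$. Split off $A$ on a third level. If $A$ has positive weight, apply Case 1 to it on two more levels.

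After $\lfloor\log m\rfloor+1$ rounds of splitting, every remaining piece is a letter or has weight zero. Counting the root, there are at most $5\log m+6$ levels. \qed

\section{Ingredient 3: Stable Witnesses and Proof of Lemma~\ref{lem:transfer}}\label{sec:transfer}

Fix an optimal script from $x$ to $y$ as in Fact~\ref{fact:script}, and a packing $\lambda$ that certifies $v\in\W(x)$. We move the packing to $y$ by moving its cut points.

For a cut point $i$ of $x$, consider the last kept parenthesis among the first $i$ positions of $x$. Let $\varphi(i)$ be its position in $y$, or $0$ if there is no such parenthesis. The map $\varphi$ is nondecreasing. Applying it to the cut points of a piece $w$ of $x$ gives a piece $w'$ of $y$ of the same kind.

\paragraph{The Result Is a Packing.} For a position $j$ of $y$, consider the first kept parenthesis of $y$ at or after $j$. Let $\kappa(j)$ be its position in $x$, or $\infty$ if there is none. Then $j\le\varphi(i)$ if and only if $\kappa(j)\le i$. Consequently,
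\begin{equation}\label{eq:cuts}
j\in(\varphi(i),\varphi(i')]\iff\kappa(j)\in(i,i'].
\end{equation}
Move the weight $\lambda_{w,u}$ to the pair $(w',u)$. By \eqref{eq:cuts}, the weight covering $j$ in $y$ equals the weight covering $\kappa(j)$ in $x$, or is zero. So the new weights form a packing of $y$.

\paragraph{Little Advantage Is Lost.} By \eqref{eq:cuts}, a kept parenthesis lies in an interval of $w$ exactly when it lies in the corresponding interval of $w'$. So $w$ and $w'$ contain the same kept nodes, placed in the same way relative to the hole if there is one. It follows that
\[ \TED(w,w')\le\#\{\text{deleted or relabeled nodes in }w\}+\#\{\text{inserted nodes in }w'\}. \]
In either packing, the pieces that contain a given node all cover its opening parenthesis, so their total weight is at most $1$. Hence
\[ \sum_{w,u}\lambda_{w,u}\,\TED(w,w')\le\TED(x,y). \]
Let $v'_u=\min\{v_u,\sum_w\lambda_{w,u}\,\adv(w',u)\}$. Then $v'\in\W(y)$ and $v'\le v$. Since the advantage is $2$-Lipschitz,
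\[ \|v-v'\|_1\le\sum_{w,u}\lambda_{w,u}\cdot2\,\TED(w,w')\le2\,\TED(x,y). \]
This proves the lemma. \qed

\section{Average Distortion of the Tree Edit Distance}

\begin{theorem}\label{thm:avg}
Let $\mu$ be a finitely supported distribution on $\F_s$, and let $\Delta=\E_{x,y\sim\mu}\TED(x,y)$. There is a map $f$ from $\F_s$ to a Hilbert space such that $\|f(x)-f(y)\|^2\le\TED(x,y)$ for all $x,y\in\F_s$, and
\[ \E_{x,y\sim\mu}\|f(x)-f(y)\|^2\ge\Omega\Big(\frac{\Delta}{\log(2s)\log(\Delta+2)}\Big). \]
\end{theorem}

\begin{proof}
We use the standard case distinction for average distortion~\cite{Rab08}. Suppose first that some ball of radius $\Delta/4$, with center $z$, has measure at least $1/4$. Let $f(x)$ be the indicator vector of $\{1,\dots,\TED(x,z)\}$. Then $\|f(x)-f(y)\|^2=|\TED(x,z)-\TED(y,z)|\le\TED(x,y)$. The triangle inequality gives $\E\TED(x,z)\ge\Delta/2$. Restricting $y$ to the ball shows that the average is at least $\frac14(\Delta/2-\Delta/4)$.

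Now suppose that every such ball has measure less than $1/4$. If $\Delta<2^{14}$, map the forests to orthogonal vectors of length $1/\sqrt2$; the average is then at least $3/4$.

Otherwise, let $T$ be the largest power of two that is at most $\Delta/(800\log\Delta)$. Then $1\le T\le s$ and $2R\le\Delta/4$. Apply Theorem~\ref{thm:dist} with $\alpha=1/16$, and let $g(x)$ be the coordinatewise square root of $\pi_x$. We have
\[ \|g(x)-g(y)\|^2=2-2\,\BC(\pi_x,\pi_y)\le\frac{120\ln N}{T}\,\TED(x,y). \]
This follows from Theorem~\ref{thm:dist} if $\TED(x,y)\le T/18$, and otherwise the right side exceeds $2$.

Fix $x$ and draw $y\sim\mu$. With probability at least $3/4$ we have $\TED(x,y)>2R$, and then no dense coordinate is available to both forests. In that event, Cauchy--Schwarz gives
\[ \BC(\pi_x,\pi_y)^2\le\sum_{u\text{ active for }y}\pi_x(u). \]
The right side has expectation at most $\alpha$. So $\E_y\BC(\pi_x,\pi_y)\le1/4+\sqrt\alpha=1/2$, and $\E\|g(x)-g(y)\|^2\ge1$. Take $f=\sqrt{T/(120\ln N)}\cdot g$.
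\end{proof}

Combining $f$ with the Poincar\'e inequality gives a nonlinear spectral gap. Place forests from $\F_s$ on the vertices of a regular graph with normalized spectral gap $\gamma$. Then the average distance over all pairs is at most $O(\log^2(2s)/\gamma)$ times the average distance over edges.

\section{From Hashing to Search: Proof of Theorem~\ref{thm:ann}}\label{sec:ann}

\subsection{Near-Linear Space}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Build a search tree as follows. At a vertex holding a set $P'\subset P$, draw a hash function for the uniform distribution on $P'$. Store one forest from each nonempty dense bucket, and recurse on each nonempty sparse bucket. A query follows its hash values. It returns the stored forest when it reaches a dense bucket, and fails when it reaches an empty bucket. Any returned forest is within distance $cr$.

A vertex at depth $j$ holds at most $p_2^jn$ forests. So every $y\in P$ reaches a dense bucket after at most $\log_{1/p_2}n+1$ hash functions. If $\TED(q,y)\le r$, then $q$ follows $y$ at each step with conditional probability at least $p_2^\epsilon$. The query therefore succeeds with probability at least $(p_2/n)^\epsilon$, and $O((n/p_2)^\epsilon)$ independent trees suffice. The sets at each depth are disjoint, which gives the time bounds.
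\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ann}(a)]
Let $\alpha=1/(2s)$ and $A=\ln(1/\alpha)\ge\ln2$, so that $\ln N=O(A)$. Choose a power of two $T=\Theta(r/\epsilon^2)$ large enough that $T\ge18r$ and $b\le\epsilon^2A/25$ in Theorem~\ref{thm:hash}. Then
\[ b+2\sqrt b\le\frac{\epsilon A}{25}+\frac{2\epsilon\sqrt A}{5}\le0.6\,\epsilon A. \]
With $\zeta=\epsilon\alpha/4$, we get $p_1\ge\alpha^{0.6\epsilon}-\zeta\ge\alpha^\epsilon$. Lemma~\ref{lem:reduction} now applies with $c=2R/r=O(\epsilon^{-2}\log(2r/\epsilon))$. Running the construction with $\epsilon/2$ absorbs the factors of $\log n$.
\end{proof}

\subsection{Logarithmic Query Time}

With polynomial space, we can prepare a child for every feature that the query might name. A dataset forest that lacks the feature stays in the child with a smaller weight, so the search tolerates some mistakes.

\begin{proof}[Proof of Theorem~\ref{thm:ann}(b)]
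Let $\alpha=1/(9s)$, let $T$ be the least power of two with $T\ge120r$, and let $t=\lfloor4\log_{1/\alpha}n\rfloor+1$.

\emph{Preprocessing.} We build a search tree of depth $t$. Each vertex has positive weights on all of $P$, and these are all $1$ at the root. At an internal vertex, apply Lemma~\ref{lem:dict} to the normalized weights. For each forest $z\in D$, store a nearest member of $P$.

Next, partition the candidates into groups whose activation probabilities sum to at most $2\alpha$. Each candidate other than a letter forms its own group. The activation probabilities of the letters sum to at most $s$, so a greedy partition puts them into at most $s/\alpha+1$ groups. Letters whose labels do not occur in $P$ join the last group.

Create one child for each group. In that child, multiply by $\alpha$ the weight of every forest for which no candidate of the group is active. The total weight of a child is at most $3\alpha\le\sqrt\alpha$ times that of its parent. A vertex has $\alpha^{-O(1)}$ children, so the tree has $\alpha^{-O(t)}=\poly(ns)$ vertices.

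\emph{Query.} At each internal vertex, find a probability vector $p\in\Q(q)$ by linear programming, and sample a coordinate from it. If it is a dense coordinate $z$, return the forest stored for $z$. Otherwise, move to the child for its group. This takes time $\poly(s)$ per level.

\emph{Analysis.} Let $y\in P$ satisfy $\TED(q,y)\le r$. If the query samples a dense coordinate $z$, then $\TED(q,z)<R$ and $\TED(z,P)<R+r$. So the answer is within distance $2R+r=O(r\log(2r))$.

Call a step a \emph{mistake} if it lowers the weight of $y$. In a mistake, the sampled coordinate is not available to $y$. By Claim~\ref{cl:glue}, such coordinates have total mass at most $3r/T\le1/40$ in $p$. So the number $M$ of mistakes has expectation at most $t/40$.

If the query reaches depth $t$, compare the weight of $y$ with the total weight:
\[ \alpha^M\le n\,\alpha^{t/2}\le\alpha^{t/4}. \]
This forces $M\ge t/4$, which has probability at most $1/10$ by Markov's inequality.
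\end{proof}

\section{Extension to Weighted Edit Costs}

Let $\Sigma$ be a finite alphabet, and let $\delta$ be a metric on $\Sigma\cup\{\bot\}$. In the weighted distance $\TED_\delta$, relabeling $\sigma$ to $\sigma'$ costs $\delta(\sigma,\sigma')$. Inserting or deleting a node labeled $\sigma$ costs $\delta(\sigma,\bot)$.

\begin{theorem}
For any $r>0$ and $\epsilon\in(0,1)$, the $(c,r)$-near neighbor problem under $\TED_\delta$ can be solved with $c=O(\epsilon^{-2}\log(2s/\epsilon))$, preprocessing time $n^{1+\epsilon}\poly(s|\Sigma|/\epsilon)$, and query time $n^\epsilon\poly(s|\Sigma|/\epsilon)$.
\end{theorem}

\begin{proof}
First suppose that all nonzero costs are integers in $[1,W]$. Fact~\ref{fact:script} and inequality \eqref{eq:subadd} still hold. Lemma~\ref{lem:heavy} holds because a script of cost $\Delta$ has at most $\Delta$ edits. Lemma~\ref{lem:transfer} holds with each edited node counted by its cost.

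In Lemma~\ref{lem:dict}, we now have $\TED_\delta(w,D)\le sW$. So the initial potential is at most $sW(2s+1)^4$, and members of $D$ have at most $s+sW$ nodes. Any of the $|\Sigma|$ letters may be active, so we count all of them in $N$. We may thus take $sW\le N\le(2sW|\Sigma|/\alpha)^{O(1)}$. The diameter is at most $2sW$, so Theorems~\ref{thm:dist} and~\ref{thm:hash} follow as before, with running times polynomial in $N$. With $\alpha=1/(2sW|\Sigma|)$, we again have $\ln N=O(\ln(1/\alpha))$. Hence Theorem~\ref{thm:ann}(a) holds with the same approximation, which does not depend on $W$, and with $\poly(sW|\Sigma|/\epsilon)$ in place of $\poly(s/\epsilon)$.

For general costs, let $c'=O(\epsilon^{-2}\log(2s/\epsilon))$ be this approximation at radius $4s$. Put $W=\lfloor4sc'\rfloor+1$, and define the integer metric
\[ \delta'=\min\{W,\lceil2s\delta/r\rceil\}. \]
A script as in Fact~\ref{fact:script} has at most $2s$ edits, so $\TED_\delta(q,y)\le r$ implies $\TED_{\delta'}(q,y)\le4s$. Conversely, a script whose $\delta'$-cost is at most $4sc'<W$ uses no truncated cost. Its $\delta$-cost is therefore at most $2c'r$. Searching under $\delta'$ at radius $4s$ solves the problem with $c=2c'$.
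\end{proof}

\end{document}
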